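\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{ass}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cX}{\mathcal X}
\newcommand{\Norm}[1]{\lVert#1\rVert}

\title{Variance Reduction and Residual Diffusivity\\ for Random Nonreversible Drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A strong nonreversible drift can drive the asymptotic variance of a Langevin sampler to zero for every observable, and its spectral gap to infinity, provided that the drift is relaxation enhancing. Few such drifts are known. We prove that almost every drift has this property, up to a degree of smoothness proportional to the dimension $d$. Any bounded drift which preserves the target becomes relaxation enhancing, almost surely, after an arbitrarily small time-independent Gaussian perturbation of regularity $0<r<(d-3)/2$. On the torus the gain is polynomial in the strength of the drift. The same method shows that a class of smooth, steady, isotropic Gaussian flows in dimension $d\ge4$, with finite effective diffusivity, has positive residual diffusivity: the effective diffusivity stays bounded away from zero as the molecular diffusivity vanishes.
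\end{abstract}

\section{Introduction}

\subsection{Motivation}
Let $\pi$ be a smooth positive probability density on $\M=\R^d$ or $\M=\T^d$. If the vector field $\gamma$ satisfies $\nabla\cdot(\pi\gamma)=0$, then for every $\alpha\in\R$ the diffusion
\begin{equation}\label{eq:sampler}
 dX_t=\big(\nabla\log\pi(X_t)+\alpha\gamma(X_t)\big)\,dt+\sqrt2\,dW_t
\end{equation}
leaves $\pi$ invariant, and its time averages can be used to estimate $\pi(f)$. Its generator is
$$
 \cL_\alpha=\cS+\alpha\cA,\qquad \cS=\Delta+\nabla\log\pi\cdot\nabla,\qquad \cA=\gamma\cdot\nabla .
$$
For a centred observable $f$, the statistical error is governed by the asymptotic variance
\begin{equation}\label{eq:variance}
 \sigma_f^2(\alpha)=2\langle f,(-\cL_\alpha)^{-1}f\rangle_\pi .
\end{equation}

Duncan, Leli\`evre and Pavliotis \cite{DLP} derived a spectral representation of \eqref{eq:variance}; see also \cite{HNW,RBS}. It shows that $\sigma_f^2(\alpha)\to0$ for all $f$ as $|\alpha|\to\infty$ exactly when $\gamma$ has no nonconstant first integral in $H^1(\pi)$. The standard drift $J\nabla\log\pi$, with $J$ a constant antisymmetric matrix, always fails this test, because it conserves $\pi$. The same paper mentions the wider family
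\begin{equation}\label{eq:J}
 \pi^{-1}\nabla\cdot(\pi J)=J\nabla\log\pi+\nabla\cdot J,\qquad J(x)^\top=-J(x),
\end{equation}
of \cite{MCF}, which can also be evaluated without the normalising constant. It leaves open how to find a drift which passes the test. We ask whether it suffices to draw the matrix field $J(x)$ at random, once and for all.

\subsection{Relaxation Enhancing Flows and Turbulent Diffusion}
A drift is called relaxation enhancing if $\cA$ has no nonconstant eigenfunction in $H^1$. On a compact manifold this is equivalent to arbitrarily fast convergence to equilibrium for large $|\alpha|$ \cite{CKRZ,FHPS}. The scarcity of examples is noted in \cite{DLP,FHPS}. Quantitative results have mostly come from flows which depend on time, either randomly \cite{BBP,CFIN} or periodically \cite{ELM,GHT}. Steady random shear flows are treated in \cite{GG}, but these always have first integrals.

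Known genericity results in differentiable dynamics concern the $C^1$ topology. A generic incompressible flow is topologically mixing \cite{Bessa}, which does not exclude discontinuous eigenfunctions. A generic volume preserving diffeomorphism with positive entropy is ergodic \cite{ACW}. At the other extreme, invariant tori of codimension one survive sufficiently smooth small perturbations of nondegenerate integrable systems \cite{Xia}. Thus relaxation enhancement can only be expected to be typical below some threshold of regularity.

As explained in \cite{DLP}, the analysis of \eqref{eq:variance} is closely related to turbulent diffusion \cite{AM,MK}. There one studies the effective diffusivity $D(\nu)$ of a particle with molecular diffusivity $\nu$ in a steady random incompressible flow. Simulations going back to Kraichnan \cite{Kr} suggest that, above two dimensions, $D(\nu)$ stays bounded away from zero as $\nu\to0$. The general lower bound is only $D(\nu)\ge\nu$.

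Rigorous results exist for planar flows \cite{FP}, for weak fluctuations about a mean flow \cite{KP}, and for critically correlated flows, where $D(\nu)=\infty$ \cite{ABK}. There are also results for discrete models \cite{CIN,EGH}. To our knowledge, no lower bound uniform in $\nu$ was known for a steady isotropic Gaussian flow with finite effective diffusivity.

The two problems share one difficulty. A trajectory in a frozen environment can return to places it has already visited, and it meets no new randomness there.

\subsection{Objectives of this paper}
We take $\gamma=\gamma_0+v$, where $\gamma_0$ is any bounded drift preserving $\pi$, and $v$ is a Gaussian field such as \eqref{eq:J}, of arbitrarily small amplitude and of regularity
$$
 0<r<\frac{d-3}{2}.
$$
Theorem~\ref{thm:as} states that $\gamma$ is almost surely relaxation enhancing, on $\T^d$ and for confining targets on $\R^d$. On the torus, Theorem~\ref{thm:rate} gives $\kappa=\kappa(d,r)>0$ such that, almost surely,
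$$
 \sigma_f^2(\alpha)\le C|\alpha|^{-\kappa}\Norm{f}_\pi^2,\qquad
 \Norm{e^{t\cL_\alpha}f}_\pi\le e^{\pi/2-c|\alpha|^\kappa t}\Norm{f}_\pi
$$
for all centred $f$ and all $|\alpha|\ge1$. It follows that relaxation enhancing drifts are $C^k$ generic whenever $d>2k+3$.

Theorem~\ref{thm:diff} concerns isotropic Gaussian flows on $\R^d$. If the spectral density is at least of order $|k|^{-1}$ near the origin, and does not decay too fast at infinity, we prove that
$$
 \E|X_T|^2\ge cT\qquad\text{for all }T\ge1\text{ and all }0\le\nu\le1 .
$$
For $d\ge4$ this class contains smooth flows with finite effective diffusivity, and for them $\liminf_{\nu\to0}D(\nu)>0$. We obtain weaker bounds for flows with shorter correlations.

The idea is to ask whether an observer who sees only the trajectory can detect that a further drift $b$ has been added. A trajectory occupies a thin set. On this set $b$ can be imitated by a divergence-free field, which the observer cannot distinguish from a fluctuation of $v$. Repeated visits to the same place do not increase the cost of the imitation. On the other hand, a slowly relaxing mode, or a small diffusivity, would make $b$ easy to detect.

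The ingredients have precedents. The Gaussian form of the posterior law of a drift is standard in nonparametric statistics \cite{PPRS}. Bounding fluctuations from below by a response is the Cram\'er--Rao method, used for diffusions in \cite{DS}. Shifts which depend on the configuration appear in arguments of Mermin--Wagner type \cite{Ri}. Our imitating field is a superposition of shear flows, that is, an application of the adjoint of the ray transform of vector fields \cite{Sh}.

Section~\ref{sec:hide} contains the two lemmas on which the results rest. In Section~\ref{sec:var} we apply them to the sampler \eqref{eq:sampler}, and in Section~\ref{sec:diff} to turbulent diffusion. Section~\ref{sec:concl} lists the questions which we leave open.

\section{Hiding a Drift in a Gaussian Environment}\label{sec:hide}

\subsection{The Information Carried by Trajectories}
Let $v$ be a centred Gaussian vector field on $\M$ with continuous realisations and $\sup_x\E|v(x)|^2<\infty$. Denote its Cameron--Martin space by $\cH$ \cite{Bog}; then $\Norm{e}_\infty\le C\Norm{e}_\cH$. Let $w$ be a deterministic, locally bounded vector field, let $\nu>0$, and suppose that
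\begin{equation}\label{eq:general}
 dX_t=(w+v)(X_t)\,dt+\sqrt{2\nu}\,dW_t
\end{equation}
is nonexplosive for almost every $v$. The symbol $\E$ denotes the average over both the environment and the noise.

For $\ell\in\{1,2\}$, let $X^1,\dots,X^\ell$ be solutions of \eqref{eq:general} in the same environment. We take them conditionally independent given $v$, with a common initial law which does not depend on $v$. Let $\cX$ be the $\sigma$-field generated by these paths up to time $T$. For a bounded deterministic vector field $b$, define
\begin{align}
 N_i&=\frac1{\sqrt{2\nu}}\int_0^T b(X^i_t)\cdot dW^i_t, \notag\\
 Q&=\inf_{e\in\cH}\Big\{\Norm{e}_\cH^2+\frac1{2\nu}\int_0^T|e-b|^2(X^1_t)\,dt
 +\frac1{2\nu}\int_0^T|e|^2(X^2_t)\,dt\Big\},\label{eq:Q}
\end{align}
where the last term is omitted if $\ell=1$. The field $e$ in \eqref{eq:Q} may depend on the whole of the trajectories.

\begin{lemma}\label{lem:info}
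If $\ell=1$, then $\E\big[\E(N_1\,|\,\cX)^2\big]\le\E Q$. If $\ell=2$, then $\E\big|\E(N_1N_2\,|\,\cX)\big|\le2\,\E Q$.
\end{lemma}

\begin{proof}
Let $(\varphi_j)$ be an orthonormal basis of $\cH$. For each $n$ write $v=v_n+\sum_{j\le n}\xi_j\varphi_j$, where $\xi\in\R^n$ is a standard Gaussian vector independent of $v_n$. Let $\cX_n$ be generated by $\cX$ and $v_n$, and put
$$
 G_{jk}=\frac1{2\nu}\sum_{i\le\ell}\int_0^T\varphi_j\cdot\varphi_k(X^i_t)\,dt,\quad
 (c_i)_j=\frac1{2\nu}\int_0^T b\cdot\varphi_j(X^i_t)\,dt,\quad
 S_i=\frac1{2\nu}\int_0^T|b|^2(X^i_t)\,dt .
$$
Fix $v_n$. By Girsanov's theorem, the law of the paths given $\xi$ has density $\exp(\xi\cdot Y-\frac12\xi\cdot G\xi)$ with respect to their law given $\xi=0$, where $Y$ is $\cX_n$-measurable. By Bayes' formula, the conditional law of $\xi$ given $\cX_n$ is Gaussian with covariance $(I+G)^{-1}$. Moreover,
$$
 N_i=\frac1{2\nu}\int_0^T b(X^i_t)\cdot\big(dX^i_t-(w+v_n)(X^i_t)\,dt\big)-c_i\cdot\xi ,
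$$
and the first term is $\cX_n$-measurable. Hence
\begin{equation}\label{eq:cov}
 \operatorname{Cov}(N_i,N_j\,|\,\cX_n)=c_i\cdot(I+G)^{-1}c_j=:S_i\delta_{ij}-Q^n_{ij}.
\end{equation}
Completing the square gives, for $z\in\R^\ell$,
\begin{equation}\label{eq:square}
 z\cdot Q^nz=\min_{e\in\operatorname{span}(\varphi_1,\dots,\varphi_n)}
 \Big\{\Norm{e}_\cH^2+\frac1{2\nu}\sum_{i\le\ell}\int_0^T|e-z_ib|^2(X^i_t)\,dt\Big\}.
\end{equation}
In particular the matrix $Q^n$ is nonnegative.

Let $M_i=\E(N_i\,|\,\cX_n)$. It\^o's isometry gives $\E N_i^2=\E S_i$, so \eqref{eq:cov} implies $\E M_i^2=\E Q^n_{ii}$. If $\ell=2$, then also
$$
 \big|\E(N_1N_2\,|\,\cX_n)\big|=|M_1M_2-Q^n_{12}|\le\tfrac12\big(M_1^2+M_2^2+Q^n_{11}+Q^n_{22}\big).
$$
By symmetry the right hand side has expectation $2\,\E Q^n_{11}$. Jensen's inequality allows us to replace $\cX_n$ by $\cX$ in both bounds. Finally, \eqref{eq:square} shows that $Q^n_{11}\le S_1$ decreases to $Q$ as $n\to\infty$.
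\end{proof}

\subsection{Divergence-Free Extension from a Thin Set}
To estimate $Q$ we need divergence-free fields with prescribed values along a trajectory. Let $d\ge2$, let $\Gamma\subset\R^d$ be compact, and let $0<\delta\le1$. For a unit vector $\theta$, let $\Pi_\theta$ be the orthogonal projection onto $\theta^\perp$. Let $\Sigma_\theta\subset\theta^\perp$ be the $\delta$-neighbourhood of the shadow $\Pi_\theta\Gamma$, and set
$$
 \beta=\sup_\theta|\Sigma_\theta|,
$$
where $|\Sigma_\theta|$ is the $(d-1)$-dimensional volume. We write $d\theta$ for the uniform probability measure on the unit sphere, and $\hat u(k)=\int u(x)e^{-2\pi ik\cdot x}dx$.

\begin{lemma}\label{lem:shear}
There is a smooth field $F$ of symmetric matrices on $\R^d$ such that:
\begin{enumerate}[(a)]
\item $F=I$ on $\Gamma$, while $0\le F\le I$ and $\nabla\cdot F=0$ everywhere;
\item $\int_U|F|\,dx\le C\beta\operatorname{diam}U$ for every ball $U$;
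\item $\hat F$ is integrable, and for every measurable $\rho\ge0$,
$$
 \int_{\R^d}\rho(|k|)\,|\hat F(k)|^2\,dk\le
 C\int\!\!\int_{\theta^\perp}\frac{\rho(|k|)}{|k|}\,e^{-2\sqrt{\delta|k|}}\,\big|\widehat{\mathbf 1_{\Sigma_\theta}}(k)\big|^2\,dk\,d\theta .
$$
\end{enumerate}
The constant $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Choose a radial probability density $\phi$ on $\R^{d-1}$, supported in the unit ball, with $|\hat\phi(k)|\le Ce^{-\sqrt{|k|}}$. A Gevrey bump function of order less than $2$ has this property. Let $\phi_\delta=\delta^{1-d}\phi(\cdot/\delta)$ and $s_\theta=\mathbf 1_{\Sigma_\theta}*\phi_\delta$ on $\theta^\perp$. Then $0\le s_\theta\le1$, $s_\theta=1$ on $\Pi_\theta\Gamma$, and $\int s_\theta\le\beta$. Define
$$
 F(x)=d\int\theta\theta^\top\,s_\theta(\Pi_\theta x)\,d\theta .
$$
Since $d\int\theta\theta^\top d\theta=I$ and $s_\theta\circ\Pi_\theta$ is constant in the direction $\theta$, properties (a) and (b) follow.

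For (c) we use the identity
\begin{equation}\label{eq:flag}
 \int\!\!\int_{\theta^\perp}\Phi(\theta,k)\,dk\,d\theta=c_d\int_{\R^d}\big[\Phi(\cdot,k)\big]_k\,\frac{dk}{|k|},
\end{equation}
where $[\,\cdot\,]_k$ is the average over unit vectors orthogonal to $k$. It follows from polar coordinates and the uniqueness of the rotation invariant probability measure on orthonormal pairs.

Write $s_\theta(\Pi_\theta x)=\int_{\theta^\perp}\hat s_\theta(k)e^{2\pi ik\cdot x}dk$ and apply \eqref{eq:flag}. This gives
$$
 \hat F(k)=\frac{d\,c_d}{|k|}\big[\theta\theta^\top\hat s_\theta(k)\big]_k,
 \qquad\text{so that}\qquad
 |\hat F(k)|^2\le\frac{C}{|k|^{2}}\big[|\hat s_\theta(k)|^2\big]_k .
$$
Multiplying by $\rho(|k|)$, integrating, and using \eqref{eq:flag} once more proves (c).
\end{proof}

\section{Analysis of the Asymptotic Variance for Random Drifts}\label{sec:var}

\subsection{Mathematical Setting}
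In this section functions may be complex valued. We write $L^2_0(\pi)$ for the functions in $L^2(\pi)$ with mean zero, and $\Norm{\cdot}_\pi$ for the norm. Sobolev spaces without the label $\pi$ refer to Lebesgue measure.

\begin{ass}\label{ass:pi}
The density $\pi$ is smooth and positive, and the embedding $H^1(\pi)\subset L^2(\pi)$ is compact.
\end{ass}

Compactness is automatic on the torus. On $\R^d$ it holds under the growth conditions on $\log\pi$ imposed in \cite{DLP}. It implies a Poincar\'e inequality.

\begin{ass}\label{ass:v}
Let $0<r<(d-3)/2$ and $m=r+d/2$. The drift is $\gamma=\gamma_0+v$, where:
\begin{enumerate}[(i)]
\item $\gamma_0$ is deterministic, bounded and measurable, with $\nabla\cdot(\pi\gamma_0)=0$;
\item $v$ is a centred Gaussian field, almost surely bounded and continuous, with $\nabla\cdot(\pi v)=0$;
\item for every ball $U$ and every antisymmetric matrix field $E\in H^{m+1}$ supported in $U$,
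$$
 \Norm{\pi^{-1}\nabla\cdot E}_\cH\le C_U\Norm{E}_{H^{m+1}} .
$$
\end{enumerate}
\end{ass}

\begin{remark}\label{rem:ex}
The main example is \eqref{eq:J}, with independent entries of $J$ above the diagonal. On $\T^d$ let each entry be a copy of
$$
 \varepsilon\sum_{k\in\mathbb Z^d}(1+|k|)^{-m-1}\zeta_k\psi_k(x),
$$
where $\varepsilon>0$, $(\psi_k)$ is the real trigonometric basis, and the $\zeta_k$ are independent standard Gaussians. The Cameron--Martin space of $J$ is $H^{m+1}$, and (iii) follows by considering $E/\pi$. The realisations of $v$ belong to $C^{r'}$ for all $r'<r$. The law of $J$ does not depend on the target.

On $\R^d$, take stationary entries with spectral density $(1+|k|^2)^{-m-1}$, and multiply them by a smooth positive weight which decays fast enough for $v$ to be bounded.
\end{remark}

Since $\gamma$ is bounded, $\cL_\alpha$ has the same domain $\mathcal D$ as $\cS$, and it generates a contraction semigroup $P_t$ on $L^2(\pi)$. Both the variance and the speed of convergence are controlled by
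$$
 \lambda(\alpha)=\inf\big\{\Norm{(\cL_\alpha-i\omega)u}_\pi:\ \omega\in\R,\ u\in\mathcal D\cap L^2_0(\pi),\ \Norm{u}_\pi=1\big\}.
$$
The antisymmetry of $\cA$ gives
\begin{equation}\label{eq:energy}
 \Norm{\nabla u}_\pi^2\le\Norm{u}_\pi\Norm{(\cL_\alpha-i\omega)u}_\pi,\qquad u\in\mathcal D .
\end{equation}
By the Poincar\'e inequality, $\lambda(\alpha)>0$ and $\cL_\alpha-i\omega$ is invertible on $L^2_0(\pi)$.

Wei \cite{Wei} proved that an $m$-accretive operator $H$ on a Hilbert space satisfies $\Norm{e^{-tH}}\le e^{\pi/2-t\Psi}$, where $\Psi$ is the infimum of $\Norm{(H-i\omega)u}$ over real $\omega$ and unit vectors $u$ in its domain. Together with \eqref{eq:variance}, this yields
\begin{equation}\label{eq:both}
 \sigma_f^2(\alpha)\le\frac{2\Norm{f}_\pi^2}{\lambda(\alpha)},\qquad
 \Norm{P_tf}_\pi\le e^{\pi/2-\lambda(\alpha)t}\Norm{f}_\pi
\end{equation}
for real $f\in L^2_0(\pi)$.

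\begin{lemma}\label{lem:mono}
If $|\alpha'|\le|\alpha|$, then $\lambda(\alpha)\ge\lambda(\alpha')/6$. If $\cA$ has a nonconstant eigenfunction in $H^1(\pi)$, then $\lambda$ is bounded.
\end{lemma}

\begin{proof}
We may assume $\alpha\ne0$. Put $s=\alpha'/\alpha$ and $\lambda'=\lambda(\alpha')$. Let $u\in\mathcal D\cap L^2_0(\pi)$ be a unit vector, and set $\mu=\Norm{(\cL_\alpha-i\omega)u}_\pi$. By \eqref{eq:energy}, the function $\phi=(\cL_{\alpha'}-is\omega)^{-1}u$ satisfies $\Norm{\phi}_\pi\le1/\lambda'$ and $\Norm{\nabla\phi}_\pi^2\le1/\lambda'$. The adjoint of $\cL_{\alpha'}-is\omega$ is $(1+s)\cS-s(\cL_\alpha-i\omega)$. Therefore
$$
 1=\big\langle\phi,(1+s)\cS u-s(\cL_\alpha-i\omega)u\big\rangle_\pi\le2\sqrt{\mu/\lambda'}+\mu/\lambda',
$$
which forces $\mu\ge\lambda'/6$.

Now let $\cA u=i\omega u$ with $u\in H^1(\pi)$ nonconstant. We may take $u$ centred and of norm one. With $\phi=(\cL_\alpha-i\alpha\omega)^{-1}u$ we get $1=-\langle\nabla\phi,\nabla u\rangle_\pi$. Hence $\lambda(\alpha)\le\Norm{\nabla u}_\pi^2$ for all $\alpha$.
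\end{proof}

\subsection{The Response to an Additional Drift}
For $f,g\in L^2(\pi)$ and a bounded vector field $b$, define the trilinear form
$$
 R^\alpha_t(f,b,g)=\int_0^t\!\!\int (P_s^*f)\;b\cdot\nabla P_{t-s}g\;d\pi\,ds .
$$
This is the first order change of $\int fP_tg\,d\pi$ when $b$ is added to the drift. The field $b$ need not preserve $\pi$. Since $2\int_0^t\Norm{\nabla P_sg}_\pi^2\,ds\le\Norm{g}_\pi^2$, we have, uniformly in $\alpha$,
\begin{equation}\label{eq:apriori}
 |R^\alpha_t(f,b,g)|\le\sqrt t\,\Norm{f}_\pi\Norm{b}_\infty\Norm{g}_\pi .
\end{equation}
Our central estimate says that a strong random drift suppresses the response. Set
$$
 M=\lceil m\rceil,\qquad \eta=\frac{d-3-2r}{d\,(d-1+2r)}>0 .
$$

\begin{proposition}\label{prop:response}
Suppose that Assumptions \ref{ass:pi} and \ref{ass:v} hold, and fix a compact set $K\subset\M$. There is a constant $C$ such that
$$
 \E\,|R^\alpha_t(f,b,g)|^2\le C\alpha^{-\eta}\,\Norm{f}_\infty^2\Norm{b}_{C^M}^2\Norm{g}_\infty^2
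$$
for all $\alpha\ge1$, $0<t\le1$, bounded $f,g$, and smooth $b$ supported in $K$.
\end{proposition}

\begin{proof}
By linearity and a partition of unity, we may assume that $f,g,b$ are real, that $\Norm{f}_\infty=\Norm{g}_\infty=\Norm{b}_{C^M}=1$, and that $b$ is supported in a small ball $U$. We regard the concentric ball $U'$ of twice the radius as a subset of $\R^d$.

\emph{Step 1: two trajectories.} Start \eqref{eq:sampler} from $\pi$, and let $N=2^{-1/2}\int_0^tb(X_s)\cdot dW_s$. The martingale representation
$$
 g(X_t)=P_tg(X_0)+\sqrt2\int_0^t\nabla P_{t-s}g(X_s)\cdot dW_s
$$
shows that $R^\alpha_t(f,b,g)=\E\big(f(X_0)g(X_t)N\,\big|\,v\big)$. With two conditionally independent copies of the process,
\begin{equation}\label{eq:RQ}
 \E\,|R^\alpha_t(f,b,g)|^2=\E\big[f(X^1_0)g(X^1_t)f(X^2_0)g(X^2_t)\,N_1N_2\big]\le2\,\E Q .
\end{equation}
Here we applied Lemma~\ref{lem:info} with $\nu=1$, $T=t$, $w=\nabla\log\pi+\alpha\gamma_0$ and the Gaussian field $\alpha v$. The Cameron--Martin norm of $\alpha v$ is $\alpha^{-1}\Norm{\cdot}_\cH$.

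\emph{Step 2: the first trajectory is thin.} Put $\delta=\alpha^{-2/(d-1+2r)}$. Then $1/\alpha\le\delta\le1$ and
\begin{equation}\label{eq:scales}
 \alpha\,\delta^{d-2}=\alpha^{-1}\delta^{-2r-1}=\alpha^{-d\eta}.
\end{equation}
Apply Lemma~\ref{lem:shear} to $\Gamma=X^1([0,t])\cap\overline U$, obtaining $F$ and $\beta$.

Let $\iota:\M\to\R^d$ be smooth, compactly supported, and equal to the identity on $\overline U$. The process $\iota(X^1_s)$ has drift at most $C\alpha(1+\Norm{\gamma}_\infty)$ and bounded diffusion coefficient. By Fernique's theorem, $\Norm{\gamma}_\infty$ has moments of all orders.

Divide $[0,t]$ into at most $2\alpha/\delta$ intervals of length at most $\delta/\alpha$. Since $\sqrt{\delta/\alpha}\le\delta$, the Burkholder--Davis--Gundy inequality shows that the oscillation of $\iota(X^1)$ on each interval has $L^{d-1}$ norm at most $C\delta$. An interval with oscillation $o$ contributes at most $C(\delta+o)^{d-1}$ to each $|\Sigma_\theta|$. Thus
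\begin{equation}\label{eq:beta}
 \E\beta\le C\alpha\,\delta^{d-2}.
\end{equation}

\emph{Step 3: the imitating field.} Let $Z=\pi Fb$, which is supported in $U$. Since $\nabla\cdot F=0$, both $|Z|$ and $|\nabla\cdot Z|$ are bounded by $C|F|\mathbf 1_U$. Parts (a) and (b) of Lemma~\ref{lem:shear} give
\begin{equation}\label{eq:Zsmall}
 \Norm{Z}_{L^{2d}}+\Norm{\nabla\cdot Z}_{L^{2d}}\le C\beta^{1/(2d)} .
\end{equation}
Part (c) and Plancherel's identity give
$$
 \int|k|(1+|k|)^{2m-1}|\hat F|^2\,dk\le C\beta\,\delta^{1-2m}.
$$
The square root of the left hand side controls the $H^m$ norm of the part of $F$ with frequencies $|k|>1$. By the Cauchy--Schwarz inequality, it also controls the $C^M$ norm of the remaining part. Hence
\begin{equation}\label{eq:Zsmooth}
 \Norm{Z}_{H^m}^2\le C\beta\,\delta^{1-2m}.
\end{equation}

On $\R^d$, decompose
$$
 Z=\nabla\cdot E+\nabla p,\qquad E_{ij}=\Delta^{-1}(\partial_jZ_i-\partial_iZ_j),\qquad p=\Delta^{-1}\nabla\cdot Z .
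$$
The kernel of $\nabla\Delta^{-1}$ is locally in $L^{2d/(2d-1)}$, so \eqref{eq:Zsmall} implies $\Norm{E}_\infty+\Norm{\nabla p}_\infty\le C\beta^{1/(2d)}$. Take a smooth cutoff $\chi$, supported in $U'$ and equal to one on $U$, and set
$$
 e=\pi^{-1}\nabla\cdot(\chi E)=Fb+\pi^{-1}\big(E\nabla\chi-\chi\nabla p\big).
$$
Elliptic regularity gives $\Norm{\chi E}_{H^{m+1}}\le C\Norm{Z}_{H^m}$. By Assumption~\ref{ass:v}(iii) and \eqref{eq:Zsmooth},
\begin{equation}\label{eq:e}
 \Norm{e}_\cH^2\le C\beta\,\delta^{1-2m},\qquad \Norm{e-Fb}_\infty^2\le C\beta^{1/d}.
\end{equation}

\emph{Step 4: the cost.} Along $X^1$ we have $Fb=b$. Conditionally on $v$ and $X^1$, each $X^2_s$ has law $\pi$. So Lemma~\ref{lem:shear}(b) gives $\E|Fb|^2(X^2_s)\le C\,\E\beta$. Insert $e$ in \eqref{eq:Q}, and use \eqref{eq:beta}, \eqref{eq:e} and Jensen's inequality:
$$
 \E Q\le C\Big(\alpha^{-1}\delta^{d-1-2m}+(\alpha\delta^{d-2})^{1/d}+\alpha\delta^{d-2}\Big).
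$$
Since $d-1-2m=-2r-1$, the right hand side is at most $C\alpha^{-\eta}$ by \eqref{eq:scales}. We conclude with \eqref{eq:RQ}.
\end{proof}

The next lemma shows that, in contrast, a slow mode produces a response which does not decay with $\alpha$.

\begin{lemma}\label{lem:slow}
Let $u\in\mathcal D$ satisfy $\Norm{u}_\pi=1$ and $\Norm{(\cL_\alpha-i\omega)u}_\pi\le\mu$. Then, for all $t>0$ and bounded $b$,
$$
 \Big|\int\bar u\;b\cdot\nabla u\,d\pi\Big|\le\frac1t\,|R^\alpha_t(\bar u,b,u)|+2\mu\sqrt t\,\Norm{b}_\infty .
$$
\end{lemma}

\begin{proof}
The function $z_s=P_su-e^{i\omega s}u$ satisfies $z_0=0$ and $\partial_sz=\cL_\alpha z+e^{i\omega s}(\cL_\alpha-i\omega)u$. Duhamel's formula and the energy identity give
$$
 \Norm{z_s}_\pi\le\mu s,\qquad\int_0^t\Norm{\nabla z_s}_\pi^2\,ds\le\tfrac12\mu^2t^2 .
$$
Because $P_s^*$ is a contraction,
$$
 \Norm{P_s^*\bar u-e^{i\omega s}\bar u}_\pi^2\le2-2\operatorname{Re}\Big(e^{-i\omega s}\int\bar u\,P_su\,d\pi\Big)\le2\mu s .
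$$
In the definition of $R^\alpha_t(\bar u,b,u)$, first replace $P_{t-s}u$ by $e^{i\omega(t-s)}u$, and then $P_s^*\bar u$ by $e^{i\omega s}\bar u$. Since $\Norm{\nabla u}_\pi\le\sqrt\mu$, each replacement causes an error of at most $\mu t^{3/2}\Norm{b}_\infty$. What remains is $te^{i\omega t}\int\bar u\,b\cdot\nabla u\,d\pi$.
\end{proof}

\subsection{Almost Every Drift is Relaxation Enhancing}
Comparing the last two results gives our first theorem.

\begin{theorem}\label{thm:as}
Suppose that Assumptions \ref{ass:pi} and \ref{ass:v} hold. Then, almost surely, $\lambda(\alpha)\to\infty$ as $|\alpha|\to\infty$. In particular, almost surely $\cA$ has no nonconstant eigenfunction in $H^1(\pi)$, the spectral gap of $\cL_\alpha$ tends to infinity, and
$$
 \lim_{|\alpha|\to\infty}\ \sup_{f\in L^2_0(\pi),\ \Norm{f}_\pi=1}\sigma_f^2(\alpha)=0 .
$$
\end{theorem}

\begin{proof}
Let $\alpha_n=2^n$. The bounds in Proposition~\ref{prop:response} are summable along this sequence. Apply them to countable dense families of test functions, and use \eqref{eq:apriori}. Almost surely,
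\begin{equation}\label{eq:vanish}
 R^{\alpha_n}_t(f,b,g)\to0\quad\text{for all }f,g\in L^2(\pi),\ b\in C_c^\infty,\ t\in\mathbb Q\cap(0,1].
\end{equation}
Fix such a realisation, and suppose that $\lambda(\alpha)$ does not tend to infinity. By Lemma~\ref{lem:mono} it is then bounded. So there are $\mu<\infty$, reals $\omega_n$ and centred unit vectors $u_n$ with $\Norm{(\cL_{\alpha_n}-i\omega_n)u_n}_\pi\le\mu$.

By \eqref{eq:energy} and Assumption~\ref{ass:pi}, a subsequence converges weakly in $H^1(\pi)$ and strongly in $L^2(\pi)$ to a centred unit vector $u$. From \eqref{eq:apriori} and \eqref{eq:vanish} we get $R^{\alpha_n}_t(\bar u_n,b,u_n)\to0$ along this subsequence. Lemma~\ref{lem:slow} now gives
$$
 \Big|\int\bar u\,b\cdot\nabla u\,d\pi\Big|\le2\mu\sqrt t\,\Norm{b}_\infty .
$$
Letting $t\to0$ shows that $\bar u\nabla u=0$ almost everywhere. The gradient of a Sobolev function also vanishes almost everywhere on its zero set. Thus $u$ is constant, which is a contradiction. The remaining claims follow from Lemma~\ref{lem:mono} and \eqref{eq:both}.
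\end{proof}

\subsection{Quantitative Estimates on the Torus}
On $\T^d$ the compactness argument can be replaced by Fourier truncation. We use Nash's estimate \cite{Nash},
\begin{equation}\label{eq:nash}
 \Norm{P_\tau u}_\infty\le C\tau^{-d/4}\Norm{u}_\pi,\qquad0<\tau\le1 .
\end{equation}
The constant does not depend on $\alpha\gamma$, because the proof involves only the Dirichlet form.

\begin{theorem}\label{thm:rate}
Let $\M=\T^d$, and suppose that Assumptions \ref{ass:pi} and \ref{ass:v} hold. There is $\kappa=\kappa(d,r)>0$ such that, almost surely, for some random $c>0$,
$$
 \lambda(\alpha)\ge c|\alpha|^\kappa\qquad\text{for all }|\alpha|\ge1 .
$$
Consequently, for all such $\alpha$, all real $f\in L^2_0(\pi)$ and all $t\ge0$,
$$
 \sigma_f^2(\alpha)\le\frac{2}{c}\,|\alpha|^{-\kappa}\Norm{f}_\pi^2,\qquad
 \Norm{P_tf}_\pi\le e^{\pi/2-c|\alpha|^\kappa t}\Norm{f}_\pi .
$$
\end{theorem}

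\begin{proof}
For $\alpha\ge1$ set $\Lambda=\alpha^{\eta/(12d+8M)}$ and $t=1/\Lambda$. Call $\alpha$ good if $|R^\alpha_t(f,b,g)|\le\alpha^{-\eta/4}$ whenever $f$ and $g$ are characters $e^{2\pi ik\cdot x}$ with $|k|\le\Lambda$, and $b$ is such a character times a coordinate vector.

By Proposition~\ref{prop:response} and a union bound, the probability that $\alpha$ is not good is at most
$$
 C\Lambda^{3d+2M}\alpha^{-\eta/2}=C\alpha^{-\eta/4}.
$$
So almost surely $2^n$ is good for all large $n$. In view of Lemma~\ref{lem:mono}, it is enough to prove the lower bound for large good $\alpha$.

Let $\mu=\max\{1,4\lambda(\alpha)\}$. Choose $\omega$ and a centred unit vector $u_0$ with $\Norm{(\cL_\alpha-i\omega)u_0}_\pi\le\mu/2$. For $\tau=1/\mu$ we have $\Norm{P_\tau u_0-e^{i\omega\tau}u_0}_\pi\le1/2$. By \eqref{eq:energy} and \eqref{eq:nash}, the centred unit vector $u=P_\tau u_0/\Norm{P_\tau u_0}_\pi$ therefore satisfies
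\begin{equation}\label{eq:u}
 \Norm{(\cL_\alpha-i\omega)u}_\pi\le\mu,\qquad\Norm{\nabla u}_\pi\le\mu^{1/2},\qquad\Norm{u}_\infty\le C\mu^{d/4}.
\end{equation}

Let $u_\Lambda$ be the part of $u$ with frequencies $|k|\le\Lambda$. Then $\Norm{u-u_\Lambda}_\pi\le C\mu^{1/2}/\Lambda$, and the Fourier coefficients of $u_\Lambda$ have $\ell^1$ norm at most $C\Lambda^{d/2}$. For $b$ as above, goodness and \eqref{eq:apriori} give
$$
 |R^\alpha_t(\bar u,b,u)|\le C\Lambda^d\alpha^{-\eta/4}+C\mu^{1/2}\Lambda^{-3/2}\le C\mu\Lambda^{-3/2}.
$$
By Lemma~\ref{lem:slow}, all Fourier coefficients of $\pi\bar u\nabla u$ with $|k|\le\Lambda$ are at most $C\mu\Lambda^{-1/2}$. By \eqref{eq:u}, this field has $L^2$ norm at most $C\mu^{1/2+d/4}$. Split its Fourier series at $|k|=\Lambda^{1/(d+2)}$, and then divide by the smooth function $\pi$. We obtain
\begin{equation}\label{eq:current}
 \Norm{\bar u\nabla u}_{H^{-1}}\le C\epsilon,\qquad\epsilon:=\mu^{1+d/4}\Lambda^{-1/(d+2)} .
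\end{equation}
The real part of $\bar u\nabla u$ is $\frac12\nabla|u|^2$, and $\pi(|u|^2)=1$. Hence also
\begin{equation}\label{eq:modulus}
 \Norm{|u|^2-1}_{L^2}\le C\epsilon .
\end{equation}

Let $u'=u-\int u\,dx$ and $\psi=-\nabla\Delta^{-1}\overline{u'}$. Since $u$ is a centred unit vector in $L^2(\pi)$, the norm $\Norm{u'}_{L^2}$ is bounded below by a positive constant. Moreover $\Norm{\psi}_{H^1}\le C$ and $\Norm{\psi}_\infty\le C\mu^{d/4}$, so that $\Norm{u\psi}_{H^1}\le C\mu^{1/2+d/4}$. Using \eqref{eq:current} and \eqref{eq:modulus},
$$
 \Norm{u'}_{L^2}^2=\int\nabla u\cdot\psi\,dx
 =\int\bar u\nabla u\cdot u\psi\,dx+\int(1-|u|^2)\nabla u\cdot\psi\,dx
 \le C\epsilon\,\mu^{1/2+d/4}.
$$
Therefore $\mu^{(d+3)/2}\ge c\Lambda^{1/(d+2)}$. This proves the lower bound with
$$
 \kappa=\frac{\eta}{(d+2)(d+3)(6d+4M)},
$$
and the consequences follow from \eqref{eq:both}.
\end{proof}

Since $\gamma_0$ is arbitrary, relaxation enhancement is also typical in the sense of Baire.

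\begin{corollary}\label{cor:generic}
Let $\pi$ be a smooth positive density on $\T^d$, and let $k\ge0$ be an integer with $d>2k+3$. In the Banach space of $C^k$ vector fields with $\nabla\cdot(\pi\gamma)=0$, those for which $\lambda(\alpha)\to\infty$ form a dense $G_\delta$ set.
\end{corollary}

\begin{proof}
Density follows by taking the field of Remark~\ref{rem:ex} with $k<r<(d-3)/2$, and letting $\varepsilon\to0$ along a sequence.

If $\lambda$ and $\tilde\lambda$ correspond to drifts $\gamma$ and $\tilde\gamma$, then \eqref{eq:energy} gives
$$
 \tilde\lambda(\alpha)\le\lambda(\alpha)+|\alpha|\,\Norm{\gamma-\tilde\gamma}_\infty\sqrt{\lambda(\alpha)},
$$
and likewise with the roles exchanged. So $\lambda(\alpha)$ is continuous in $\gamma$. By Lemma~\ref{lem:mono}, the set in question is $\bigcap_n\bigcup_\alpha\{\gamma:\lambda(\alpha)>n\}$.
\end{proof}

\section{Diffusion in a Steady Gaussian Flow}\label{sec:diff}
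We now let $v$ be a centred stationary Gaussian field on $\R^d$, $d\ge2$, with covariance
$$
 \E\,v(x)v(y)^\top=\int e^{2\pi ik\cdot(x-y)}\Big(I-\frac{kk^\top}{|k|^2}\Big)g(|k|)\,dk .
$$

\begin{ass}\label{ass:g}
We have $\int(1+|k|^4)\,g(|k|)\,dk<\infty$. For some $c>0$ and $2-d<a\le1$,
$$
 g(|k|)\ge c\,|k|^{-a}e^{-\sqrt{|k|}}\qquad\text{for all }k\ne0 .
$$
\end{ass}

The realisations of $v$ are $C^1$, divergence free and of sublinear growth. The Cameron--Martin space consists of the real divergence-free fields with $\Norm{e}_\cH^2=\int|\hat e|^2/g\,dk<\infty$. For $0\le\nu\le1$ consider
$$
 dX_t=v(X_t)\,dt+\sqrt{2\nu}\,dW_t,\qquad X_0=0 .
$$

We use two classical consequences of incompressibility. First, $v(X_t)$ has the law of $v(0)$ for every $t$, and this remains true if a constant is added to the drift \cite{Zi,KLO}. Second, for $\nu>0$ the transition density is at most $C(\nu t)^{-d/2}$, with $C$ depending only on $d$ \cite{Nash}.

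Fix a unit vector $n$, and define the effective diffusivity by
$$
 D(\nu)=\liminf_{T\to\infty}\frac{\E(n\cdot X_T)^2}{2T}.
$$
If $\int|k|^{-2}g\,dk<\infty$ and $\nu>0$, then $D(\nu)$ is finite and $X$ satisfies a central limit theorem \cite{AM,KLO}. The function $g=|k|^{-1}e^{-\sqrt{|k|}}$ satisfies this condition for $d\ge4$, as well as Assumption~\ref{ass:g} with $a=1$. The corresponding flow is $C^\infty$.

\begin{theorem}\label{thm:diff}
Suppose that Assumption \ref{ass:g} holds. There is $c>0$ such that, for all $T\ge1$ and all $0\le\nu\le1$,
\begin{equation}\label{eq:msd}
 \E(n\cdot X_T)^2\ge c\,T^{\frac{d-2+a}{d-1}} .
\end{equation}
In particular, if $a=1$, then $\inf_{0\le\nu\le1}D(\nu)>0$. If $4-d<a<1$, then
\begin{equation}\label{eq:Dpoly}
 D(\nu)\ge c\,\nu^{\frac{1-a}{d-3}},\qquad 0<\nu\le1 .
\end{equation}
\end{theorem}

\begin{proof}
Assume first that $\nu>0$.

\emph{Step 1: a Cram\'er--Rao inequality.} Let $N=(2\nu)^{-1/2}\,n\cdot W_T$. If the constant $\epsilon n$ is added to the drift, the mean of $v(X_t)$ is still zero, so the mean of $n\cdot X_T$ is $\epsilon T$. By Girsanov's theorem,
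$$
 \E\Big[(n\cdot X_T)\exp\Big(\epsilon N-\frac{\epsilon^2T}{4\nu}\Big)\Big]=\epsilon T .
$$
Differentiating at $\epsilon=0$ gives $\E[(n\cdot X_T)N]=T$. Since $X_T$ is a function of the path, we may replace $N$ by $\E(N\,|\,\cX)$. The Cauchy--Schwarz inequality and Lemma~\ref{lem:info}, with $\ell=1$ and $b=n$, yield
\begin{equation}\label{eq:CR}
 T^2\le\E(n\cdot X_T)^2\;\E Q .
\end{equation}

\emph{Step 2: exact imitation.} Apply Lemma~\ref{lem:shear} to $\Gamma=X([0,T])$ with $\delta=1$. The field $e=Fn$ is divergence free and equals $n$ on the trajectory. The term of \eqref{eq:Q} which contains $1/\nu$ therefore vanishes. By Lemma~\ref{lem:shear}(c) and Assumption~\ref{ass:g},
\begin{equation}\label{eq:Qshadow}
 Q\le\Norm{e}_\cH^2\le C\int I_\theta\,d\theta,\qquad
 I_\theta=\int_{\theta^\perp}|k|^{a-1}\big|\widehat{\mathbf 1_{\Sigma_\theta}}(k)\big|^2dk .
\end{equation}

\emph{Step 3: the size of the shadows.} For integers $0\le j<T$, put
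$$
 \rho_j=1+\sup_{j\le s\le j+1}|X_s-X_j| .
$$
Since $v(X_s)$ has the law of $v(0)$, all moments of $\rho_j$ are bounded uniformly in $j$ and $\nu$. The set $\Sigma_\theta$ is covered by the balls $B_j\subset\theta^\perp$ with centres $\Pi_\theta X_j$ and radii $\rho_j$. Thus $\beta\le C\sum_j\rho_j^{d-1}$, and $\E\beta^s\le C_sT^s$ for $s\ge1$.

In $I_\theta$, use $|\widehat{\mathbf 1_{\Sigma_\theta}}|\le\beta$ for $|k|\le\beta^{-1/(d-1)}$, and Plancherel's identity for the remaining $k$. As $2-d<a\le1$, this gives
$$
 I_\theta\le C\beta^{\frac{d-a}{d-1}},\qquad\text{and hence}\qquad\E Q\le CT^{\frac{d-a}{d-1}} .
$$
Together with \eqref{eq:CR}, this proves \eqref{eq:msd} for $\nu>0$. As $\nu\to0$, the position $X_T$ converges almost surely to its value for $\nu=0$, and it is bounded in $L^4$. So \eqref{eq:msd} also holds for $\nu=0$.

\emph{Step 4: proof of \eqref{eq:Dpoly}.} Put $q=d-2+a$, so that $2<q<d-1$. Up to a constant factor, $I_\theta$ is the Riesz energy $\iint_{\Sigma_\theta\times\Sigma_\theta}|x-y|^{-q}\,dx\,dy$. Let $L\ge1$. Pairs with $|x-y|\le L$ contribute at most $C\beta L^{1-a}$.

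If $x\in B_i$, $y\in B_j$ and $|x-y|>L$, then
$$
 L+|\Pi_\theta(X_i-X_j)|\le4\rho_i\rho_j|x-y| .
$$
Because $q<d-1$, we also have $\int(L+|\Pi_\theta z|)^{-q}d\theta\le C(L+|z|)^{-q}$. Therefore
$$
 Q\le C\beta L^{1-a}+C\sum_{i,j}(\rho_i\rho_j)^{d-1+q}\,\big(L+|X_i-X_j|\big)^{-q}.
$$
Choose $s>1$ with $sq<d$. By the bound on the transition density, the $L^s$ norm of the last factor is at most $C(L+\sqrt{\nu|i-j|})^{-q}$. H\"older's inequality and $q>2$ give
$$
 \E Q\le CT\big(L^{1-a}+\nu^{-1}L^{2-q}\big).
$$
The two terms are equal for $L=\nu^{-1/(d-3)}$. With this choice, \eqref{eq:Dpoly} follows from \eqref{eq:CR}.
\end{proof}

\begin{remark}
The case $\nu=0$ is a statement about the streamlines of $v$. For example, a three dimensional flow satisfying Assumption~\ref{ass:g} with $a=0$ has $\E|X_T|^2\ge c\sqrt T$. The value $a=-2$ includes flows whose stream matrix has finite range of dependence. For these, \eqref{eq:Dpoly} gives $D(\nu)\ge c\nu^{3/(d-3)}$ when $d\ge7$.
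\end{remark}

\section{Conclusions and Further Work}\label{sec:conclusions}
In dimension at least four, the condition under which a nonreversible drift eliminates the asymptotic variance of every observable can be met by choosing the drift at random. The admissible smoothness grows linearly with the dimension, and on the torus the improvement is polynomial. The same mechanism gives positive residual diffusivity for a class of steady Gaussian flows. No hyperbolicity or ergodicity of the underlying flow is used.

The following questions are not settled by our arguments.
\begin{enumerate}
\item The threshold $r<(d-3)/2$ comes from \eqref{eq:scales}, and we do not claim that it is sharp. Theorems \ref{thm:as} and \ref{thm:rate} say nothing in dimension three.
\item The exponent $\kappa$ is small, and the constants depend on the target and on $d$. Our bounds do not imply a gain in computational cost once the time step is reduced to accommodate a large $\alpha$.
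\item Hamiltonian drifts $J\nabla V$ with $J$ constant are not covered, since the shear flows of Lemma~\ref{lem:shear} are not Hamiltonian in general.
\item For $a<1$ we obtain no lower bound on $D(\nu)$ which is uniform in $\nu$. By \eqref{eq:CR} and \eqref{eq:Qshadow}, it would suffice to show that $\E\int I_\theta\,d\theta\le CT$ uniformly in $\nu$. We also give no uniform upper bound on $D(\nu)$.
\end{enumerate}

\end{document}
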